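# Betti Geometric Langlands correspondence for adjoint groups over punctured curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the tamely ramified Betti Geometric Langlands equivalence for every semisimple group of adjoint type, over a curve of any genus with any number of ramification points.

**Contents.** 1. Introduction. 2. General constructions. 3. Automorphic side. 4. Spectral side. 5. Langlands duality.

## 1. Introduction

### 1.1. Main result

Let $G$ be a complex semisimple group of adjoint type, with Borel subgroup $B$, unipotent radical $N\subset B$, and $T=B/N$. Its dual group $G^\vee$ is simply connected. Let $X$ be a connected smooth projective complex curve of genus $g$, let $S\subset X$ be a nonempty finite set, and put $U=X\setminus S$.

Write $\mathrm{Bun}_G(X,S)$ and $\mathrm{Bun}_G(X,\tilde S)$ for the stacks of $G$-bundles with reductions along $S$ to $B$ and to $N$ respectively. On either stack, $Sh_{\mathcal N}$ denotes the dg category of all complexes of sheaves of $\mathbb C$-vector spaces with singular support in the global nilpotent cone.

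Write $\mathrm{Loc}(U)$ for the Betti stack of $G^\vee$-local systems on $U$, and form the derived fiber products
$$\mathrm{Loc}(X,\tilde S)=\mathrm{Loc}(U)\times_{(G^\vee/G^\vee)^S}(B^\vee/B^\vee)^S,\qquad \mathrm{Loc}(X,S)=\mathrm{Loc}(U)\times_{(G^\vee/G^\vee)^S}(N^\vee/B^\vee)^S .$$

**1.1.1. Theorem.** *There are equivalences of dg categories*
$$\mathrm{IndCoh}(\mathrm{Loc}(X,\tilde S))\simeq Sh_{\mathcal N}(\mathrm{Bun}_G(X,\tilde S)),\tag{1.1}$$
$$\mathrm{IndCoh}_{\mathcal N}(\mathrm{Loc}(X,S))\simeq Sh_{\mathcal N}(\mathrm{Bun}_G(X,S)).\tag{1.2}$$
*The first intertwines the spectral actions of $\mathrm{QCoh}(\mathrm{Loc}(U))$ and the affine Hecke actions at all points of $S$. The second is its base change along $\{1\}\to (T^\vee)^S$.*

The ring $R_0$ of functions on $\mathrm{Loc}(U)$ acts on every automorphic sheaf. Let $Sh_!\subset Sh_{\mathcal N}$ consist of the bounded complexes that are extended by zero from a finite type open substack and have stalks finitely generated over $R_0$.

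**1.1.2. Corollary.** *There is an equivalence $\mathrm{Coh}(\mathrm{Loc}(X,S))\simeq Sh_!(\mathrm{Bun}_G(X,S))$.*

**1.1.3. Remark.** For $G=\mathrm{PGL}(2)$ and the pair of pants, $R_0$ is generated by the three boundary traces. Finite generation of the stalks then means constructibility, and the corollary gives the first equivalence of Nadler and Yun [NY1], with complex coefficients.

**1.1.4. Remark.** Equivalence (1.2) is the one conjectured in [NY1, §1.3], following [BN1]. That conjecture also asks for compatibility with parabolic induction, which we do not prove. We also do not identify the image of the structure sheaf with the Whittaker sheaf, and we do not treat groups with nontrivial center.

### 1.2. Sketch of proof

The right side of (1.1) has a Whittaker version $\mathcal C$, which should be quasi-coherent sheaves on the smooth stack $\mathrm{Loc}(U)=(G^\vee)^d/G^\vee$. It is generated by projective objects $c$ corepresenting microstalks. The main task is to show that the internal endomorphism algebra $A(c)$ is an Azumaya algebra on $(G^\vee)^d$.

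**1.2.1. Connection.** The derived Satake category has a canonical class of degree two. On $\mathcal C$ this class is trivialized near each puncture. Comparing the trivializations along arcs between punctures lifts every vector field on $(G^\vee)^d$ to a derivation of $H^*A(c)$. Together with a finiteness theorem, this makes each $H^qA(c)$ a vector bundle off a closed subset of codimension at least $\lfloor d/2\rfloor$.

**1.2.2. Adding punctures.** That subset contains the reducible local systems, and we never analyze it directly. Instead we add punctures, which makes its codimension as large as we like. A module with connection supported in large codimension contributes to derived restrictions only in very negative degrees. When the new punctures are removed again, we find that $H^qA(c)$ is a vector bundle everywhere. The unramified equivalence then computes its fiber at the trivial local system.

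**1.2.3. Coherent sheaves.** We obtain a fully faithful functor from $\mathrm{QCoh}(\mathrm{Loc}(X,\tilde S))$ to the automorphic category. Artin vanishing and reduction theory show that its right adjoint identifies compact automorphic sheaves with coherent complexes.

### 1.3. Motivations and earlier work

Nadler and Yun studied the pair of pants as the missing building block in a plan to prove the Betti correspondence by degenerating the curve. Theorem 1.1.1 supplies this block in every rank. Combined with spectral gluing [BN2], it also gives Verlinde formulas for the automorphic categories, though we do not compare them with the gluing functor of [NY3].

Two equivalences are inputs to our proof. One is the unramified correspondence [GLC]. The other is the tame local correspondence of Dhillon and Taylor [DT1, DT2], which extends [AB, B]. Earlier global results with tame ramification include [NY1], the rank two eigensheaves on the four-punctured line of [U], and the de Rham work of Færgeman [F] and Nam [Na] on eigensheaves, the spectral action and the Langlands functor. Færgeman and Kjærsgaard [FK] proved local constancy of the unramified category in the curve. To our knowledge, (1.1) and (1.2) were not known for any simple group of rank at least two on a hyperbolic punctured curve.

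Several ideas come from elsewhere.

- Beraldo [Be1] identified the integrated spherical category with categorified differential operators on the stack of local systems, and §5.1 is an elementary form of this idea. A flat connection on the endomorphisms of the Whittaker sheaf over the irreducible locus appears in [GLC, IV], where it is constructed using opers.
- Section 3 adapts the contraction method of [DG] and the microlocal arguments of [AGKRRV] to level structures and universal coefficients.
- The use of exactness of Hecke functors follows [FR, T].
- Section 5.4 is in the spirit of [B, DT2], and Lemma 5.4.2 is an analogue of a result of [Be2].

### 1.4. Conventions

Categories are $\mathbb C$-linear dg categories, functors are derived, and $\mathrm{Hom}$ denotes the complex of morphisms. The $t$-structure on sheaves is the perverse one. We fix local coordinates at $S$, and a square root of $\omega_X$ to remove the usual sign from the Satake equivalence. We write $W_f$ and $W^{\mathit{aff}}$ for the finite and extended affine Weyl groups.

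## 2. General constructions

### 2.1. Nilpotent sheaves

Put $\mathrm{Bun}_S=\mathrm{Bun}_G(X,\tilde S)$ and $\mathcal A_S=Sh_{\mathcal N}(\mathrm{Bun}_S)$, and write $\mathcal A_\varnothing$ for the unramified category. Covectors on $\mathrm{Bun}_S$ are Higgs fields, and $\mathcal N$ is a closed conic Lagrangian [NY3]. Objects of $\mathcal A_S$ are therefore weakly constructible, that is, constructible with no finiteness condition on stalks. They are locally constant along $T^S$-orbits.

Adding full level structure along a large multiple of $S$ presents any finite type open substack of $\mathrm{Bun}_S$ as the quotient of a smooth quasi-projective variety by a unipotent group. We call this variety a *chart*.

We use the following standard facts about weakly constructible complexes [KS, Sch].

- The $!$-pushforward along an affine morphism is left $t$-exact.
- Suppose the graph of a holomorphic $dh$ meets a complex conic Lagrangian $\Lambda$ transversally at a smooth point. On sheaves with singular support in $\Lambda$, the suitably shifted stalk of the vanishing cycles $\phi_h$ is $t$-exact and detects whether this point is in the singular support. It is called the *microstalk*.
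- On nilpotent sheaves, stalks, costalks and microstalks commute with limits and colimits, so they are corepresented by compact objects.

Call an object $c$ *projective* if it is compact and $\mathrm{Hom}(c,-)$ is $t$-exact. Such objects lie in degrees $\le 0$. The objects corepresenting microstalks are projective and generate $\mathcal A_S$.

### 2.2. Spherical Hecke action

For $V\in\mathrm{Rep}(G^\vee)$, let $H_V$ be the Hecke functor to sheaves on $\mathrm{Bun}_S\times U$, and let $V\star_x-$ be its value at $x\in U$. On $\mathcal A_S$ these functors are locally constant in $x$, and they define an action of $\mathrm{QCoh}(\mathrm{Loc}(U))$ [NY2].

Fix $u\in U$ and set
$$Y=\mathrm{Hom}(\pi_1(U,u),G^\vee)\simeq (G^\vee)^d,\qquad R=\mathcal O(Y),\qquad R_0=R^{G^\vee}.$$
For a compact object $c$ in a module category over $\mathrm{QCoh}(\mathrm{Loc}(U))$, the internal Hom is the equivariant complex of $R$-modules
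$$\underline{\mathrm{Hom}}(c,F)=\mathrm{Hom}(c,\mathcal O(G^\vee)\star_uF).$$
We write $A(c)$ for the $R$-algebra $\underline{\mathrm{Hom}}(c,c)$.

**2.2.1. Theorem** ([GLC], Betti version)**.** *There is a $\mathrm{QCoh}(\mathrm{Loc}(X))$-linear equivalence $\mathcal A_\varnothing\simeq\mathrm{IndCoh}_{\mathcal N}(\mathrm{Loc}(X))$.*

We need one class from the derived Satake category. Let $\mathfrak a=(\mathfrak g^\vee)^*$, and let $\mathrm{act}_V:V\to\mathfrak a\otimes V$ be the action map. By [BF], the loop-rotation equivariant spherical category is monoidally equivalent to Harish-Chandra bimodules for $U_\hbar(\mathfrak g^\vee)$, with $\mathfrak g^\vee$ and $\hbar$ in degree two. Under this equivalence $V$ corresponds to $U_\hbar\otimes V$, on which the left and right actions of $\mathfrak g^\vee$ differ by $\hbar$ times the action on $V$.

The canonical element of $\mathfrak g^\vee\otimes\mathfrak a$ therefore gives a morphism $\kappa:\mathbf 1\to\mathfrak a[2]$ with
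$$\kappa\star V-V\star\kappa=\pm\hbar\cdot\mathrm{act}_V.\tag{2.1}$$
Since $\kappa$ is equivariant for coordinate changes, it defines a family $\kappa_x$ over $x\in U$.

Over $U\times U$ we now have two morphisms of kernels $V_y\to\mathfrak a_x\star V_y[2]$, namely $\kappa_x\star V_y$ and $V_y\star\kappa_x$. They are canonically identified where $x\neq y$, so their difference is a class with supports on the diagonal. The kernels are locally acyclic over $U\times U$, so such a class amounts to a morphism $V\to\mathfrak a\otimes V$. We call this morphism the residue.

**2.2.2. Lemma.** *The residue is $\pm\mathrm{act}_V$.*

*Proof.* The statement is local, so take the curve to be $\mathbb A^1$ and work equivariantly for dilations. The class of the diagonal restricts to $\pm\hbar$ at $(0,0)$. Hence the left side of (2.1) is $\pm\hbar$ times the residue. Finally, $\hbar$ is not a zero divisor. ∎

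### 2.3. Affine Hecke action

Let $\mathcal H$ be the universal monodromic affine Hecke category. It acts on $\mathcal A_S$ by $\star_s$ at each $s\in S$. It contains the standard and costandard objects $\Delta_w$ and $\nabla_w$, the Wakimoto objects $J_\lambda$, the central sheaves $Z(V)$, and the big tilting object $\Xi$ of the finite Hecke category. We have $\nabla_w^{-1}=\Delta_{w^{-1}}$, and $J_\lambda=\nabla_\lambda$ for dominant $\lambda$. Put
$$\mathit{St}=B^\vee/B^\vee\times_{G^\vee/G^\vee}B^\vee/B^\vee,\qquad\mathcal M=\mathrm{QCoh}(B^\vee/B^\vee),\qquad\mathcal E=\mathrm{QCoh}(G^\vee/G^\vee).$$

**2.3.1. Theorem** ([DT1, DT2, T])**.**

1. *There is a monoidal equivalence $\mathcal H\simeq\mathrm{IndCoh}(\mathit{St})$ over $T^\vee\times T^\vee$. It takes $\Xi$, $J_\lambda$, $Z(V)$ to $\mathcal O_{\mathit{St}}$, $\mathcal O_\Delta(\lambda)$, $V\otimes\mathcal O_\Delta$, where $\mathcal O_\Delta$ is the structure sheaf of the diagonal.*
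2. *The Iwahori–Whittaker module of $\mathcal H$ is $\mathcal M$, and its category of $\mathcal H$-linear endofunctors is $\mathcal E$. Here $V\otimes\mathcal O$, with its tautological automorphism, acts by $Z(V)$, with its monodromy.*
3. *The two-sided ideal generated by $\Xi$ is $\mathcal M\otimes_{\mathcal E}\mathcal M=\mathrm{QCoh}(\mathit{St})$. Its inclusion has a continuous $\mathcal H$-bilinear right adjoint.*
4. *Each $Z(V)\star\Xi$ is tilting.*

Convolution with $\Delta_w$ is left $t$-exact on $\mathcal A_S$, and convolution with $\nabla_w$ is right $t$-exact. Tilting objects therefore act by $t$-exact functors.

Fix small disjoint discs $D_s$ around the points $s\in S$. The construction of $Z$ by nearby cycles gives natural isomorphisms
$$Z(K)\star_sF\simeq K\star_xF,\qquad x\in D_s\setminus\{s\},\quad F\in\mathcal A_S,\tag{2.2}$$
for $K$ in the derived spherical category (see [G] and [NY1, §2.3]). They commute with modifications outside $D_s$. For $K\in\mathrm{Rep}(G^\vee)$, they respect tensor products, the central structure and monodromy.

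### 2.4. Whittaker category

Define
$$\mathcal C_S=\mathcal M^{\otimes S}\otimes_{\mathcal H^{\otimes S}}\mathcal A_S,\qquad \mathcal C_\varnothing=\mathcal A_\varnothing .$$
The spherical Hecke functors act on $\mathcal C_S$ and commute with an action of $\mathcal E^{\otimes S}$. Theorem 2.3.1(3) gives a fully faithful functor with continuous right adjoint,
$$\mathcal M^{\otimes S}\otimes_{\mathcal E^{\otimes S}}\mathcal C_S\hookrightarrow\mathcal A_S.\tag{2.3}$$

The map $B^\vee/B^\vee\to G^\vee/G^\vee$ is proper with trivial relative dualizing complex, and the direct image of $\mathcal O$ is free of rank $\#W_f$. Pullback and pushforward along it give functors $\iota:\mathcal C_S\to\mathcal A_S$ and $\mathrm{av}:\mathcal A_S\to\mathcal C_S$. They are adjoint on both sides, and
$$\iota\circ\mathrm{av}\simeq\Xi_S\star-,\qquad\mathrm{av}\circ\iota\simeq\mathrm{Id}^{\oplus\#W_f^S}.\tag{2.4}$$
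Here $\Xi_S$ denotes $\Xi$ applied at every point of $S$.

Since the monad $\Xi_S\star-$ is $t$-exact, $\mathcal C_S$ has a $t$-structure for which $\iota$ and $\mathrm{av}$ are $t$-exact. It is generated by the projective objects $\mathrm{av}(c)$, with $c\in\mathcal A_S$ projective. For $S\ne\varnothing$, Theorem 2.3.1 and (2.2) give two further properties.

**(W1)** The functors $V\star_x-$ are $t$-exact on $\mathcal C_S$. In particular, $A(c)$ lies in degrees $\le0$ for projective $c$.

**(W2)** On the homotopy category of $\mathcal C_S$, the action of the free modules $V\otimes\mathcal O\in\mathcal E^{\otimes S}$ and of their morphisms agrees with the spectral action, through the boundary map $\mathrm{Loc}(U)\to(G^\vee/G^\vee)^S$.

## 3. Automorphic side

### 3.1. Unstable bundles

For $n\ge 2g+\#S$, let $j:\mathrm{Bun}^{\le n}\hookrightarrow\mathrm{Bun}_S$ be the finite type open substack where the Harder–Narasimhan coweight $\nu$ of the underlying bundle satisfies $\nu\le n\rho^\vee$.

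Suppose $b\notin\mathrm{Bun}^{\le n}$, and expand $\nu-n\rho^\vee$ in simple coroots. Its inner product with its own positive part is positive. So some $\alpha_i^\vee$ with positive coefficient has $\langle\alpha_i,\nu\rangle>n$. The Harder–Narasimhan reduction of $b$ induces a reduction to the corresponding maximal parabolic $P=MN_P$, with two properties:

(a) every bundle with a $P$-reduction of the same degree lies outside $\mathrm{Bun}^{\le n}$;

(b) the bundles associated with $\mathfrak n_P$ and its $P$-subquotients have all slopes $>n$.

**3.1.1. Proposition.** *The functor $j_!$ takes $Sh_{\mathcal N}(\mathrm{Bun}^{\le n})$ into $\mathcal A_S$.*

*Proof.* Suppose the singular support of $j_!F$ has components not contained in $\mathcal N$. Each is the conormal variety of a $T^S$-invariant substack of the complement of $\mathrm{Bun}^{\le n}$. Working in a finite type open substack, choose a maximal such substack $\Sigma$, and regard it in $\mathrm{Bun}_G(X,S)$. Let $b\in\Sigma$ be a general point and $\theta$ a non-nilpotent conormal covector at $b$. Near $b$ the singular support lies in $\mathcal N\cup T^*_\Sigma$. Take $P$ as above.

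By (b), the subquotients of $\mathfrak n_P$ twisted by $\mathcal O(-S)$ have no $H^1$. Hence the $P$-reduction splits to $M$, and the splitting can be chosen so that the center of $M$ preserves the flags at $S$. This gives $\mathbb G_m\to\mathrm{Aut}(b)$ acting on $\mathfrak n_P$ with positive weights.

The same vanishing shows that the weights on the tangent space $T_b$ are $\le0$. Since $b$ is general, the $P$-reductions along $\Sigma$ form a family in constant relative position to the flags. So the weights on $T_b\Sigma$ are also $\ge0$, hence zero. The weight zero component $\theta_0$ of $\theta$ is a limit of $\mathbb G_m$-translates of $\theta$. It is therefore non-nilpotent and conormal to $\Sigma$.

Add level structure at a point of $U$, so that $b$ lifts to a $\mathbb G_m$-fixed point $w$ of a smooth variety. Cut out an invariant smooth subvariety through $w$ whose tangent space maps isomorphically to $T_b$. Linearizing the action gives a smooth invariant map $W_0\times\mathbb C^m\to\mathrm{Bun}_G(X,S)$, where $W_0$ is a ball of fixed points and $\mathbb G_m$ contracts $\mathbb C^m$. Near $w$ the preimage of $\Sigma$ lies in $W_0$.

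Lift this map to $\mathrm{Bun}_S$ and let $K$ be the pullback of $j_!F$. Then $K$ is constant along $\mathbb R_{>0}$-orbits, and it vanishes on $W_0$ by (a). So $K$ has no cohomology on the product of an open subset of $W_0$ with a ball around $0\in\mathbb C^m$. It follows that $\phi_h(K)_w=0$ for every function $h$ pulled back from $W_0$.

We can choose such an $h$ with $dh_w=\theta_0$ and with a nondegenerate critical point on the preimage of $\Sigma$. Then $\phi_h(K)_w$ is the microstalk at $\theta_0$, which is nonzero. This is a contradiction. ∎

We regard $Sh_{\mathcal N}(\mathrm{Bun}^{\le n})$ as a subcategory of $\mathcal A_S$ through $j_!$. It is generated by one projective object, corepresenting a finite sum of microstalks. Every compact object of $\mathcal A_S$ is a compact object of one of these subcategories.

For $b\in\mathrm{Bun}_S$ put $a(b)=\dim\mathrm{Aut}(b)$.

**3.1.2. Lemma.** *Let $F$ be weakly constructible, with stalk $F_b$ in degrees $\ge a(b)$ for every $b$. Then $V\star_xF$ lies in perverse degrees $\ge0$ for every $V\in \mathrm{Rep}(G^\vee)$.*

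*Proof.* We may assume that $F$ is supported on a finite type open substack. By Rosenlicht's theorem on unipotent group actions, a chart has a stratification by invariant smooth affine varieties along which $F$ is locally constant. The corresponding stratum of $\mathrm{Bun}_S$ through $b$ has dimension $\ge-a(b)$. So the restriction of $F$ to each stratum lies in perverse degrees $\ge0$, and $F$ is a finite extension of the $!$-extensions of these restrictions.

On charts, the Hecke correspondence is affine over the product of its source and target. Its part over an affine stratum of the source is therefore affine over the target. Artin vanishing gives the claim. ∎

Since $a$ is bounded on $\mathrm{Bun}^{\le n}$, the lemma shows in particular that $j_!$ has finite cohomological amplitude.

**3.1.3. Lemma.** *Fix $n$ and $s\in S$. For each $b\in\mathrm{Bun}_S$ there are $b'\in\mathrm{Bun}^{\le n}$ and $w\in W^{\mathit{aff}}$ such that*
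$$F_b\simeq(\nabla_w\star_sF)_{b'}[a(b')-a(b)]\qquad\text{for all }F\in\mathcal A_S.$$

*Proof.* Suppose $b\notin\mathrm{Bun}^{\le n}$ and take $P$ as above. On the formal disc at $s$, choose a maximal torus common to $P$ and to the Iwahori subgroup defined by $b$. The gradients of the simple affine roots span the weight space and satisfy a linear relation with positive coefficients. So one of them is a root of $\mathfrak n_P$. Let $\tau$ be the corresponding simple reflection.

By (b), $H^1(\mathfrak n_P(-S-s))=0$, so $\mathrm{Aut}(b)$ surjects onto the root group of $\tau$. It therefore acts transitively on the affine line of $\tau$-modifications of $b$. If $b_1$ is one of these modifications, then $(\Delta_\tau\star_sF)_b\simeq F_{b_1}[-1]$. Equivalently,
$$F_b\simeq(\nabla_\tau\star_sF)_{b_1}[-1].$$
By (b) again, $H^0((\mathfrak g/\mathfrak p)(s))=0$. So $\mathrm{Aut}(b_1)$ preserves the $P$-reduction and maps trivially to the opposite root group. Hence $a(b_1)=a(b)-1$.

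Repeat until a point $b'\in\mathrm{Bun}^{\le n}$ is reached. Any simple modification changes $a$ by at most one, so the resulting word in simple reflections is reduced. ∎

### 3.2. Finiteness

**3.2.1. Lemma.** *Let $V$ be the sum of the fundamental representations. Let $v:K\to K'$ be a morphism of bounded weakly constructible complexes on $\mathrm{Bun}_S$. Suppose $H_V(v)$ factors through a complex that is locally constant along $U$. Then the image of each ${}^pH^i(v)$ has nilpotent singular support.*

*Proof.* Work on charts. Let $\Lambda\not\subset\mathcal N$ be a component of the singular support of $K\oplus K'$, and let $(b,\theta)$ be a general point of $\Lambda$. We must show that $v$ induces zero on the microstalk there.

Choose $x\in U$ with $\theta(x)$ not nilpotent, and let $M$ be the centralizer of its semisimple part. Then $\mathrm{ad}\,\theta(x)$ is invertible on $\mathfrak m^\perp$. So after a gauge transformation near $x$, the Levi $M$ is standard and $\theta\in\mathfrak m[[t]]\,dt$. Some fundamental coweight $\lambda$ central in $M$ has $\langle\lambda,\theta(x)\rangle\ne0$.

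Write $H_{V_\lambda}=q_*(p^*(-)\otimes\mathrm{IC}_\lambda)$, and let $z$ be the modification of $b$ by $t^\lambda$ at $x$. Both $p$ and $q$ are smooth at $z$. The field $\theta$ extends to a Higgs field $\theta'$ on the modified bundle, and at $z$ we have
$$p^*\theta=q^*(\theta',\xi),\qquad\xi=\pm\langle\lambda,\theta(x)\rangle\in T_x^*U .$$
Indeed, $p^*\theta-q^*\theta'$ vanishes on tangent vectors that fix $x$, and $\xi$ is found by evaluating it on the family of modifications $(t-y)^\lambda$.

Consider the points of the $q$-fiber near $z$ at which $q^*(\theta',\xi)$ is pulled back along $p$. They lie in the zero scheme of the vector field defined by $\theta$ on the affine Grassmannian. The tangent space to the fiber at $z$ lies in $\mathfrak m^\perp((t))/\mathfrak m^\perp[[t]]$, where $\mathrm{ad}\,\theta$ is invertible. So $z$ is an isolated reduced point of this locus. Consequently, if $h$ has differential $(\theta',\xi)$ at $q(z)$ and generic Hessian, the graph of $d(h\circ q)$ meets $p^*\Lambda$ transversally over $z$.

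By proper base change, $\phi_h(H_{V_\lambda}K)_{q(z)}$ is the cohomology of the $q$-fiber with coefficients in a complex whose support near $z$ is contained in $\{z\}$. Up to shift, it therefore contains $\phi_{h\circ q}(p^*K)_z$, the microstalk of $K$ at $(b,\theta)$, as a direct summand. The same holds for $K'$, compatibly with $v$. Since $\xi\ne0$, the functor $\phi_h(-)_{q(z)}$ kills complexes that are locally constant along $U$. Thus $v$ induces zero on the summand. ∎

Call a bounded complex of sheaves of $R$-modules *$R$-constructible* if it is weakly constructible for an algebraic stratification and has finitely generated stalks.

**3.2.2. Proposition.** *Let $F_0\in\mathcal A_S$, and regard $F=\mathcal O(G^\vee)\star_uF_0$ as a complex of sheaves of $R$-modules. On any chart, each ${}^pH^i(F)$ is a filtered union of $R$-constructible perverse subsheaves.*

*Proof.* Let $\mathcal K$ be the category of $R$-constructible complexes on $\mathrm{Bun}_S$ extended by zero from a finite type open substack. Take $V$ as in Lemma 3.2.1, and let $\mathcal V$ be the associated universal local system of $R$-modules on $U$. Put $H=H_V$ and $Q(K)=K\boxtimes_R\mathcal V$. By the definition of the spectral action, $HF\simeq QF$.

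The functors $H$ and $Q$ have left adjoints $H^L$ and $Q^L$, given by the dual operation followed by a shifted $!$-pushforward along $U$. All four functors preserve $R$-constructibility and finite type support.

Let $K\to F$ be a morphism with $K\in\mathcal K$. The map $HK\to HF\simeq QF$ factors through $QQ^LHK$. So $K\to F$ factors through the pushout $K'\in\mathcal K$ of
$$K\longleftarrow H^LHK\longrightarrow H^LQQ^LHK .$$
By the triangle identity, $HK\to HK'$ factors through $QQ^LHK$. Lemma 3.2.1 shows that the image of ${}^pH^i(K)\to{}^pH^i(K')$ is nilpotent for every $i$.

Consider the filtered system of all $K\to F$ with $K\in\mathcal K$, and let $F'$ be its colimit. We have shown that each of its perverse cohomologies is ind-isomorphic to a system of nilpotent sheaves. Colimits of nilpotent sheaves are nilpotent, and costalks commute with them. On a chart, stalks and costalks have finite amplitude. Dévissage along the perverse filtration thus shows that $F'$ is nilpotent, that ${}^pH^i(F')=\mathrm{colim}\,{}^pH^i(K)$, and that the costalks of $F'$ are the colimits of the costalks of the $K$.

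Costalks are corepresented by objects of $\mathcal K$, so these colimits are the costalks of $F$. Hence $F'\simeq F$, and the assertion follows. ∎

**3.2.3. Proposition.** *In $Sh_{\mathcal N}(\mathrm{Bun}^{\le n})$, a perverse sheaf with stalks finitely generated over $R_0$ is compact, and every perverse cohomology of a compact object is of this form. Consequently, $\mathrm{Ext}^i(F,F')$ is finitely generated over $R_0$ for all compact $F,F'\in\mathcal A_S$.*

*Proof.* Let $F$ be perverse with finitely generated stalks, and choose a Noether normalization $R_1\subset R_0$. The category is $R_1$-linear, so each of its objects is naturally a complex of sheaves of $R_1$-modules. As such, $F$ has perfect stalks. Using a finite semialgebraic triangulation of a chart, we see that $\mathrm{Hom}_{R_1}(F,-)$ commutes with direct sums of nilpotent sheaves.

By the Koszul resolution of the diagonal of $\mathrm{Spec}\,R_1$, the complex $\mathrm{Hom}_{R_1}(F,F')$ is $\mathrm{Hom}(F,F')$ tensored with an exterior algebra. So $F$ is compact.

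Next let $c$ be the projective generator, put $\mu=\mathrm{Hom}(c,-)$, and set $F=j^*(\mathcal O(G^\vee)\star_uj_!c)$. Then $\mu({}^pH^0F)$ is an equivariant $R$-module whose invariants are $\mu({}^pH^0c)$. By Proposition 3.2.2 and compactness, the map $c\to{}^pH^0F$ factors through an $R$-constructible subsheaf. So the $R$-submodule generated by $\mu({}^pH^0c)$ is finitely generated. The Reynolds operator shows that $\mu({}^pH^0c)$ is finitely generated over $R_0$. The stalks of ${}^pH^0c$ are then finitely generated too, since the objects corepresenting them lie in the thick subcategory generated by $c$.

The top perverse cohomology of any compact object is a quotient of a finite sum of copies of ${}^pH^0c$. It therefore has finitely generated stalks and is compact. Truncating it away leaves a compact object, and we conclude by descending induction. The assertion about $\mathrm{Ext}$ reduces to the case $F=c$, where it now follows. ∎

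## 4. Spectral side

### 4.1. Moduli of local systems

**4.1.1. Lemma.** *Let $M$ be an equivariant $R$-module whose isotypic components are finitely generated over $R_0$. Then $M$ is coherent off a closed subset of $Y=(G^\vee)^d$ of codimension at least $\lfloor d/2\rfloor$.*

*Proof.* Call a tuple good if it lies in no proper parabolic and its centralizer is the center. By Richardson's stability criterion and Luna's slice theorem, the good tuples form an open set that is a torsor under $G^\vee/Z(G^\vee)$ over an open subset of $\mathrm{Spec}\,R_0$.

Decompose $M$ by central characters, and tensor each summand with a nonzero representation of the opposite character. On the good locus the result descends to its module of invariants, which is coherent. Finally, a generic pair is good, and a tuple is good as soon as one of $\lfloor d/2\rfloor$ disjoint pairs in it is good. ∎

**4.1.2. Lemma.** *Every Azumaya algebra on $\mathrm{Loc}(U)$ is the endomorphism algebra of a vector bundle.*

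*Proof.* The space $G^\vee$ is $2$-connected, and hence so is the homotopy quotient of $Y$ by $G^\vee$. Thus $H^2(\mathrm{Loc}(U),\mu_m)=0$, and every $\mathrm{PGL}(m)$-torsor lifts to $\mathrm{SL}(m)$. ∎

### 4.2. Modules with connection

We say that a module on a smooth affine variety *has a connection* if every vector field lifts to an operator on it satisfying the Leibniz rule. No flatness is required. A coherent module with a connection is locally free, because its Fitting ideals are stable under all vector fields.

**4.2.1. Lemma.** *Let $Y$ and $Y'$ be smooth connected affine varieties, and let $y\in Y'$. Let $M$ be a module with connection on $Y\times Y'$ that is coherent off a closed subset of codimension $n\ge2$. Then there is a surjection from $M$ to a vector bundle $\overline M$ that induces an isomorphism on $\mathrm{Tor}_p^{\mathcal O(Y')}(-,\mathbb C_y)$ for $p<n-\dim Y$.*

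*Proof.* Let $j$ be the inclusion of the complement of the closed subset. Then $j^*M$ is locally free, so $j_*j^*M$ (underived) is coherent. The image $\overline M$ of $M$ in it is coherent and has a connection, so it is a vector bundle. The kernel $M_0$ has a connection, and its support has dimension at most $\dim Y+m-n$, where $m=\dim Y'$. We must show that $\mathrm{Tor}_p(M_0,\mathbb C_y)=0$ for $p<n-\dim Y$.

Shrink $Y'$ so that $y$ is cut out by étale coordinates $t_1,\dots,t_m$. On the local cohomology module $M^i=H^i_{Y\times y}(M_0)$, the $t_k$ act locally nilpotently, and there are operators $\partial_k$ with $[\partial_k,t_l]=\delta_{kl}$. As in Kashiwara's lemma, $t_1$ is surjective. Its kernel is preserved by $t_k$ and $\partial_k$ for $k\geq2$. By induction, the Koszul cohomology of $M^i$ with respect to $t_1,\dots,t_m$ is concentrated in degree zero.

It follows that the degree $i$ Koszul cohomology of $M_0$, which is $\mathrm{Tor}_{m-i}(M_0,\mathbb C_y)$, embeds in $M^i$. By Grothendieck's vanishing theorem, $M^i=0$ for $i>\dim Y+m-n$. ∎

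### 4.3. Coherent sheaves

Write $\mathfrak L=\mathrm{Loc}(X,\tilde S)$, with projection $\pi:\mathfrak L\to\mathrm{Loc}(U)$. It is a quasi-smooth closed substack of a $(G^\vee/B^\vee)^S$-bundle over $\mathrm{Loc}(U)$.

**4.3.1. Lemma.** *There are finitely many line bundles $\mathcal O(\lambda)$ on $\mathfrak L$ and an integer $m$ with the following properties. If the complexes $\pi_*E(\lambda)$ are coherent, then so is $E\in\mathrm{QCoh}(\mathfrak L)$. If they lie in degrees $\le0$, respectively $\ge0$, then $E$ lies in degrees $\le m$, respectively $\ge-m$.*

*Proof.* Pull back to $Y$ and push forward to $Y\times(G^\vee/B^\vee)^S$. The structure sheaf of the diagonal of $(G^\vee/B^\vee)^S$ lies in the thick subcategory generated by finitely many exterior products of line bundles. This expresses $E$ through the $\pi_*E(\lambda)$ by a fixed finite sequence of cones and retracts. ∎

**4.3.2. Lemma.** *There is a morphism $\mathcal W\to\mathcal O_\Delta$ on $\mathit{St}$, with $\mathcal W$ perfect, whose cone is a finite extension of objects $V\otimes\mathcal O_\Delta[k]$ with $k\ge2$.*

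*Proof.* Let $\widetilde G^\vee$ be the Grothendieck alteration. The embedding $i:\mathit{St}\to(\widetilde G^\vee\times\widetilde G^\vee)/G^\vee$ has smooth target and conormal bundle $\mathfrak a\otimes\mathcal O$. Take $\mathcal W=i^*i_*\mathcal O_\Delta$. Its cohomology in degree $-k$ is $\Lambda^k\mathfrak a\otimes\mathcal O_\Delta$. ∎

## 5. Langlands duality

### 5.1. The connection

**5.1.1. Proposition.** *Let $c\in\mathcal C_S$ be projective, with $S\neq\varnothing$. Every vector field on $Y$ lifts to a degree zero derivation of the graded algebra $H^*A(c)$.*

*Proof.* Choose disjoint arcs between punctures that cut $U$ into a disc containing $u$. Let $\eta_1,\dots,\eta_d$ be the dual free generators of $\pi_1(U,u)$, drawn in $U^\circ=U\setminus\bigcup D_s$. Fix one arc $\gamma$, shortened so that its ends lie in the punctured discs. It meets one generator $\eta$ transversally at a single point $p$, and misses the others.

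We will lift the left-invariant vector fields on the factor of $Y$ indexed by $\eta$. This suffices, because $R$ is central in $H^*A(c)$ and these fields generate all vector fields as $\gamma$ varies.

*Trivialization at the ends.* For $x\in D_s\setminus\{s\}$, the isomorphism (2.2) identifies the action of $\kappa_x$ on the functor $\Xi\star_s-$ with that of
$$Z(\kappa)\star\Xi\in\mathrm{Ext}^2_{\mathcal H}(\Xi,Z(\mathfrak a)\star\Xi)=H^2(\mathit{St},\mathfrak a\otimes\mathcal O)=0 .$$
The vanishing holds because the direct image of $\mathcal O_{\mathit{St}}$ on $G^\vee/G^\vee$ is free. Choose a nullhomotopy. By (2.4) it gives a nullhomotopy of $\kappa_x$ on $\iota\circ\mathrm{av}$, hence on $\mathrm{av}\circ\iota\circ\mathrm{av}\circ\iota$, and hence on its summand $\mathrm{Id}_{\mathcal C_S}$. This nullhomotopy is built from modifications inside the discs, so it commutes with Hecke functors at points of $U^\circ$, in families. Fix such a nullhomotopy at each end of $\gamma$.

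*Framings.* A framing of $F\in\mathcal C_S$ is a nullhomotopy of the family
$$\kappa_x:F\to\mathfrak a\star_xF[2],\qquad x\in\gamma,$$
that extends the given nullhomotopies at the ends. The obstruction to a framing lies in $\mathrm{Ext}^1(F,\mathfrak a\star_pF)$. By (W1), $c$ has a framing $h$. For $y\in U^\circ\setminus\gamma$, any framing of $F$ induces one of $V\star_yF$, compatibly with parallel transport in $U^\circ\setminus\gamma$.

Let $F,F'$ be framed and let $f\in\mathrm{Ext}^i(F,F')$. The two framings give two nullhomotopies of $\kappa\circ f$ over $\gamma$, which agree at the ends. Their difference is a class
$$\partial f\in\mathrm{Ext}^i(F,\mathfrak a\star_pF').$$
By construction, $\partial$ satisfies the Leibniz rule for composition and commutes with $V\star_u-$. It vanishes on tensor constraints and on maps induced by morphisms of representations.

Identify $\mathfrak a\star_p-$ with $\mathfrak a\star_u-$ along the part of $\eta$ from $u$ to $p$. Apply $\partial$ to morphisms $c\to\mathcal O(G^\vee)\star_uc[i]$, and use the canonical trivialization of $\mathfrak a\otimes\mathcal O(G^\vee)$. We obtain a derivation
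$$\partial:H^*A(c)\to\mathfrak a\otimes H^*A(c).$$

*Restriction to $R$.* The ring $R$ is generated by the matrix coefficients of the holonomies $\mathrm{hol}_{\eta_k}\in\mathrm{End}(V\star_uc)$. If $\eta_k\ne\eta$, its holonomy preserves the framing, so $\partial\,\mathrm{hol}_{\eta_k}=0$.

For $\eta$, consider the square $\gamma\times\eta$ with coordinates $(x,y)$. On it we have two families of maps $V\star_yc\to\mathfrak a\star_xV\star_yc[2]$, namely $\kappa_x(V\star_yc)$ and $V\star_y\kappa_x(c)$. They are identified away from $(p,p)$. They have a common nullhomotopy on the boundary, given by the end trivializations on two sides and by $V\star_uh$ on the other two. Each family thus defines a relative class in $\mathrm{Ext}^0(V\star_uc,\mathfrak a\star_uV\star_uc)$.

The first class is $\pm\mathrm{hol}_\eta^{-1}\,\partial\,\mathrm{hol}_\eta$, by the definition of $\partial$. The second is zero, since $V\star_yh$ extends the nullhomotopy over the whole square. Their difference is the residue at $(p,p)$, so Lemma 2.2.2 gives
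$$\partial\,\mathrm{hol}_\eta=\pm\,\mathrm{hol}_\eta\circ\mathrm{act}_V .$$
Pairing $\partial$ with elements of $\mathfrak g^\vee$ gives the required lifts. ∎

### 5.2. Compatibility with changing level structure

Let $\mathbb C_1\in\mathcal E$ be the skyscraper sheaf at the identity. We use the same symbol for its exterior powers in $\mathcal E^{\otimes S}$, that is, for the skyscraper at the identity of $(G^\vee)^S$.

**5.2.1. Proposition.** *Let $x\notin S$, with $S$ possibly empty. There is an adjoint pair of continuous functors*
$$\ell_x:\mathcal C_{S\cup\{x\}}\rightleftarrows\mathcal C_S:r_x,$$
*commuting with Hecke modifications away from $x$, with the following properties.*

1. *The functor $r_x$ is $t$-exact.*
2. *The unit $\mathrm{Id}\to r_x\ell_x$ is the action at $x$ of the surjection $\mathcal O\to\mathbb C_1$.*
3. *If $S\ne\varnothing$, every projective object of $\mathcal C_S$ is a summand of $\ell_x(c')$ for some projective $c'$.*

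Part (2) is a form of the geometric Casselman–Shalika formula; compare [BGMRR].

*Proof.* Let $f^*:\mathcal A_S\to\mathcal A_{S\cup\{x\}}$ be the pullback, shifted to be $t$-exact. It has a left adjoint $f_\sharp$, and $f^*f_\sharp=e\star_x-$, where $e\in\mathcal H$ is a shifted constant sheaf on $G$. If $\delta$ denotes the unit sheaf on the affine Grassmannian, then $\mathrm{Hom}_{\mathcal H}(K,e)=\mathrm{Hom}(K\star\delta,\delta)$.

Let $w$ be the shortest element of $W_f\rho^\vee W_f$. Put $\Delta=\Delta_w\star\delta$ and $\nabla=\nabla_w\star\delta$. Define
$$r_x=\mathrm{av}_x\circ(\Delta_w\star_x-)\circ f^*,\qquad\ell_x=f_\sharp\circ(\Delta_w^{-1}\star_x-)\circ\iota_x .$$

(1) Every dominant coweight strictly below $\rho^\vee$ is singular. So each simple constituent of the cone of $\Delta\to\nabla$ is equivariant for a minimal non-Borel parabolic of $G$, and is therefore killed by $\Xi$. Hence $\Xi\star\Delta\simeq\Xi\star\nabla$, and $r_x$ is both left and right $t$-exact.

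(2) The composite $r_x\ell_x$ is the action of the direct image $E\in\mathcal E$ of $\Delta_w\star e\star\Delta_w^{-1}$. Since $\Xi$ is self-dual,
$$\mathrm{Hom}(V\otimes\mathcal O,E)=\mathrm{Hom}(Z(V)\star\Xi\star\Delta,\Delta)=\mathrm{Hom}(Z(V)\star\Xi\star\Delta,\nabla).$$
The convolution of a tilting object with a standard object has a standard filtration. So this complex lies in degree zero, and its dimension is the multiplicity of $\Delta$ in $Z(V)\star\Xi\star\Delta$. Computing in the Grothendieck group, this multiplicity is the coefficient of $e^{\rho^\vee}$ in
$$\mathrm{ch}(V)\sum_{v\in W_f}\mathrm{sgn}(v)\,e^{v\rho^\vee}.$$
By the Weyl character formula it equals $\dim V^{G^\vee}$.

Thus $E$ is a one-dimensional module with trivial $G^\vee$-action. It is supported at the identity, since objects in the image of $r_x$ have trivial Hecke monodromy around $x$. The unit is induced by a map $\mathcal O\to E$, which is nonzero because $\ell_x\ne0$.

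(3) The composite $\ell_xr_x$ is modification at $x$ by a bounded constructible spherical kernel, which is nonzero by (2). Its perverse cohomologies are representations of $G^\vee$. By (W1), a nonzero representation acts $t$-exactly and conservatively on $\mathcal C_S$. So $r_x$ kills no nonzero object of the heart.

Hence the objects $\ell_x(c')$, which are projective by (1), generate $\mathcal C_S$. A finite sum of them maps to a given projective object surjectively on $H^0$, and this map splits. ∎

### 5.3. Construction of functor

From now on $S\neq\varnothing$.

**5.3.1. Proposition.** *For projective $c\in\mathcal C_S$, each $H^{-q}A(c)$ is a vector bundle on $Y$.*

*Proof.* Fix $q$, and add a finite set $S'$ of new punctures. The representation variety becomes $Y\times Y'$ with $Y'=(G^\vee)^{S'}$. Let $\ell:\mathcal C_{S\cup S'}\to\mathcal C_S$ be the composite of the $\ell_x$. By Proposition 5.2.1(3), $c$ is a summand of $\ell(c')$ with $c'$ projective. So $A(c)$ is a summand of
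$$A(\ell c')=\underline{\mathrm{Hom}}(c',\mathbb C_1\star_{S'}c').$$
Resolve $\mathbb C_1$ by free equivariant modules and apply (W2). This gives a first quadrant spectral sequence
$$\mathrm{Tor}_p^{\mathcal O(Y')}(H^{-k}A(c'),\mathbb C_1)\Longrightarrow H^{-p-k}A(\ell c').\tag{5.1}$$

Each $H^{-k}A(c')$ has a connection, by Proposition 5.1.1. Its isotypic components are finitely generated over the invariant functions, by Proposition 3.2.3 and (2.4). By Lemma 4.1.1 it is coherent off a closed subset of codimension at least $n=\lfloor\#S'/2\rfloor$.

Take $S'$ so large that $n>\dim Y+q+1$. By Lemma 4.2.1, the terms of (5.1) with $0<p\le q+1$ vanish, and those with $p=0$ are vector bundles on $Y$. So $H^{-q}A(\ell c')$ is a vector bundle, and so is its summand $H^{-q}A(c)$. ∎

**5.3.2. Proposition.** *For nonzero projective $c\in\mathcal C_S$, the algebra $A(c)$ is concentrated in degree zero and is Azumaya.*

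*Proof.* Let $\sigma\in Y$ be the trivial representation, and let $\ell:\mathcal C_S\to\mathcal A_\varnothing$ remove all the punctures. By Theorem 2.2.1, the compact object $\ell c$ is a coherent complex on $\mathrm{Loc}(X)$. Let $E$ be its pullback to the quasi-smooth affine derived scheme $Y\times_{(G^\vee)^S}\{1\}$. Then
$$\mathrm{End}(E)=\underline{\mathrm{Hom}}(c,\mathbb C_1\star_Sc)$$
lies in degrees $\le0$. The cohomological operators on $E$ therefore vanish, so $E$ has zero singular support and is perfect [AG, Theorem 4.2.6].

The fiber $\mathrm{End}(E_\sigma)$ also lies in degrees $\le 0$, so $E_\sigma$ lies in a single degree. Thus $E$ is a shifted vector bundle near $\sigma$. With $m=\dim(G^\vee)^S$, we conclude that $\mathrm{End}(E)\otimes_R\mathbb C_\sigma$ lies in degrees $[-m,0]$. Proposition 5.2.1(2) and (W2) also give an isomorphism of algebras
$$H^0(A(c)\otimes_R\mathbb C_\sigma)\simeq\mathrm{End}(E_\sigma).\tag{5.2}$$

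We claim that $A(c)\otimes_R\mathbb C_\sigma$ has no negative cohomology. Let $F\in\mathcal C_S$ be the result of acting on $c$ by the direct image of $\mathbb C$ along $\sigma:\mathrm{pt}\to\mathrm{Loc}(U)$. Define a complex $M$ on $(G^\vee/G^\vee)^S$ by
$$\mathrm{Hom}(K,M)=\mathrm{Hom}(K\star_Sc,F).$$
Then $\mathrm{Hom}(\mathcal O,M)=A(c)\otimes_R\mathbb C_\sigma$. By (W2), the cohomology sheaves of $M$ are supported at the identity.

The dual of $\mathbb C_1$ is $\mathbb C_1[-m]$. So for every representation $V$ of $(G^\vee)^S$,
$$\mathrm{Hom}(V\otimes\mathbb C_1,M)\simeq V^*\otimes(\mathrm{End}(E)\otimes_R\mathbb C_\sigma)[-m],$$
which lies in degrees $\ge0$. The local cohomology complex of $M$ at the identity therefore lies in degrees $\ge0$. This complex is $M$ itself, and the claim follows.

By Proposition 5.3.1 and the connectedness of $Y$, the algebra $A=A(c)$ is a vector bundle in degree zero. By Proposition 5.1.1, the cokernel of $A\otimes_RA^{op}\to\mathrm{End}_R(A)$ has a connection, so it is locally free. It vanishes at $\sigma$ by (5.2), and hence everywhere. Since both sides have the same rank, $A$ is Azumaya. ∎

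**5.3.3. Theorem.** *There is a $t$-exact equivalence $\mathcal C_S\simeq\mathrm{QCoh}(\mathrm{Loc}(U))$, linear over $\mathrm{QCoh}(\mathrm{Loc}(U))\otimes\mathcal E^{\otimes S}$.*

*Proof.* Fix a nonzero projective object $c$; one exists because $\mathcal C_S\neq 0$. For any projective $c'$, the idempotent of $c$ in the Azumaya algebra $A(c\oplus c')$ is nowhere zero, so it generates the unit ideal. Taking invariants, we see that $c'$ is a summand of some $V\star_uc$.

Thus $c$ generates $\mathcal C_S$ over $\mathrm{QCoh}(\mathrm{Loc}(U))$, and $\mathcal C_S$ is the category of equivariant $A(c)$-modules. Lemma 4.1.2 gives a $\mathrm{QCoh}(\mathrm{Loc}(U))$-linear equivalence matching projective objects with vector bundles.

It follows that the projective objects form an ordinary additive category. So do the free modules on $\mathrm{Loc}(U)$ and on $(G^\vee/G^\vee)^S$, which act on it. These additive categories determine the dg categories and their actions, by passing to complexes and ind-completing. Hence (W2), together with the fact that (2.2) commutes with modifications in $U^\circ$, identifies the action of $\mathcal E^{\otimes S}$ with pullback along the boundary map. ∎

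The nonvanishing of $\mathcal C_S$ used above, and in Proposition 5.2.1, can be seen directly. By Proposition 3.1.1, $\mathcal A_S$ contains a nonzero bounded sheaf $F$ of finite type support. If $\mathcal C_S$ were zero, the ideal generated by $\Xi_S$ would kill $F$. The argument of Lemma 5.4.2 below, which for such an object uses only Lemmas 3.1.2 and 4.3.2, would then give $\mathrm{Hom}(F,F)=0$.

Combining Theorem 5.3.3 with (2.3), we obtain a fully faithful functor
$$\Phi:\mathrm{QCoh}(\mathfrak L)=\mathcal M^{\otimes S}\otimes_{\mathcal E^{\otimes S}}\mathrm{QCoh}(\mathrm{Loc}(U))\hookrightarrow\mathcal A_S$$
with a continuous right adjoint $L$. Both functors are linear over $\mathrm{QCoh}(\mathrm{Loc}(U))\otimes\mathcal H^{\otimes S}$, and $\pi_*\circ L=\mathrm{av}$.

### 5.4. Equivalence

**5.4.1. Lemma.** *The functor $L$ has finite cohomological amplitude and takes compact objects to coherent complexes.*

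*Proof.* We have $\pi_*(LF)(\lambda)=\mathrm{av}(J_\lambda\star F)$. For each $\lambda$, this functor of $F$ has finite amplitude and preserves compactness. Apply Lemma 4.3.1. ∎

By adjunction, $\Phi$ preserves objects that are bounded above, and the right adjoint $L^R$ of $L$ preserves objects that are bounded below.

**5.4.2. Lemma.** *Let $F\in\mathcal A_S$ be bounded above, and let $F'\in Sh_{\mathcal N}(\mathrm{Bun}^{\le n})$ be bounded below. Then $\mathrm{Hom}(F,F')\simeq\mathrm{Hom}(LF,LF')$.*

*Proof.* Replacing $F$ by the cone of $\Phi LF\to F$, we may assume $LF=0$. We must then show that $\mathrm{Hom}(F,F')=0$.

Apply the complex $\mathcal W$ of Lemma 4.3.2 to $F$ at every point of $S$. The result lies both in the image of $\Phi$ and in the kernel of $L$, so it is zero. By (2.2), $F$ is therefore a finite extension of objects $V\star_uF[k]$ with $k\ge2$. Iterating, we can make all the shifts $k$ as large as we like.

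By Lemma 3.1.2, the objects $V^*\star_uF'$ are bounded below uniformly in $V$. So for fixed $i$, the group
$$\mathrm{Ext}^i(V\star_uF[k],F')=\mathrm{Ext}^{i-k}(F,V^*\star_uF')$$
vanishes for all $V$ once $k$ is large. ∎

**5.4.3. Proposition.** *Compact objects of $\mathcal A_S$ are bounded, and $L$ is fully faithful on them.*

*Proof.* Let $F$ be compact in $Sh_{\mathcal N}(\mathrm{Bun}^{\le n})$. We take truncations in this category, where they preserve compactness by Proposition 3.2.3. The complex $LF$ is bounded, and $L\circ j_!$ has finite amplitude. So the map $L(\tau^{<-k}F)\to LF$ is zero for large $k$, and $LF$ is a summand of $L(\tau^{\ge-k}F)$.

By Lemma 5.4.2 the corresponding idempotent lifts. We obtain a bounded compact object $F_1$ and a map $F\to F_1$ that becomes an isomorphism under $L$. Its cone $K$ satisfies $\mathrm{Hom}(K,\tau^{\ge i}K)=0$ for every $i$, again by Lemma 5.4.2. Hence $K=0$, and $F$ is bounded. Full faithfulness now follows from the same lemma. ∎

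**5.4.4. Proposition.** *Every $E\in\mathrm{Coh}(\mathfrak L)$ is the image under $L$ of a compact object.*

*Proof.* Put $F=L^RE$. Then $LF\simeq E$, and $F$ is bounded below and right orthogonal to the kernel of $L$. We claim that there is a constant $m$ such that $F_b$ lies in degrees $\ge a(b)-m$ for every $b\in\mathrm{Bun}_S$.

Fix $n$ and $s\in S$. By Lemma 3.1.3, it suffices to bound $(\nabla_w\star_sF)_{b'}$ from below, uniformly in $w\in W^{\mathit{aff}}$ and $b'\in\mathrm{Bun}^{\le n}$. The stalks at these points $b'$ are corepresented by finitely many compact objects $c$, up to isomorphism.

Every $w$ lies in $W_f\lambda W_f$ for a dominant $\lambda$. So $\nabla_w\simeq h\star J_\lambda\star h'$, with $h$ and $h'$ in a fixed finite set of invertible objects of $\mathcal H$. The kernel of $L$ is stable under $\mathcal H$, so $J_\lambda\star_sh'\star_sF$ is again right orthogonal to it. Therefore
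$$\mathrm{Hom}(c,\nabla_w\star_sF)\simeq\mathrm{Hom}\big(L(h^{-1}\star_sc),\,L(h'\star_sF)(\lambda)\big).$$
The first argument ranges over finitely many bounded complexes. The second is a line bundle twist of one of finitely many complexes that are bounded below. This proves the claim.

Let $F_k$ be the extension by zero of $F|_{\mathrm{Bun}^{\le k}}$. It satisfies the same stalk bound, so by Lemma 3.1.2 the $F_k$ are uniformly bounded below. Thus $E=\mathrm{colim}\,LF_k$ is a filtered colimit that is uniformly bounded below. Since $E$ is coherent, $\mathrm{Hom}(E,-)$ commutes with such colimits, and $E$ is a retract of some $LF_k$.

Write $F_k$ as a filtered colimit of compact objects of $Sh_{\mathcal N}(\mathrm{Bun}^{\le k})$. By Proposition 3.2.3, we may truncate them so that they are uniformly bounded below. The same argument then shows that $E$ is a retract of $LK$ for a compact $K$. By Proposition 5.4.3, this retract is the image of a summand of $K$. ∎

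Thus $L$ is an equivalence from the compact objects of $\mathcal A_S$ to $\mathrm{Coh}(\mathfrak L)$, linear over $\mathrm{Perf}(\mathrm{Loc}(U))$ and $\mathrm{Coh}(\mathit{St})^{\otimes S}$. Passing to ind-completions gives (1.1), with the asserted compatibilities.

### 5.5. Equivariant version

It remains to prove (1.2) and Corollary 1.1.2. Pullback along the $T^S$-torsor $\mathrm{Bun}_S\to\mathrm{Bun}_G(X,S)$ is monadic. Its monad is the action of the skyscraper algebra at $1\in(T^\vee)^S$. Hence (1.1) gives
$$Sh_{\mathcal N}(\mathrm{Bun}_G(X,S))\simeq\mathrm{IndCoh}(\mathfrak L)\otimes_{\mathrm{QCoh}((T^\vee)^S)}\mathrm{Vect}.\tag{5.3}$$

The derived fiber of $\mathfrak L$ over $1$ is $\mathrm{Loc}(X,S)$. By [AG, §7.6 and §8.4], the right side of (5.3) consists of the ind-coherent sheaves on this fiber whose singular support lies in the image of the space of singularities of $\mathfrak L$.

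A singular covector of $\mathrm{Loc}(X,S)$ is a horizontal section of the adjoint local system that lies in the chosen Borel subalgebra at each $s\in S$. It comes from $\mathfrak L$ exactly when it lies in each nilradical, which happens exactly when it is nilpotent. This proves (1.2) and completes the proof of Theorem 1.1.1.

Finally, by Propositions 3.2.3 and 5.4.3, an object of $\mathcal A_S$ is compact exactly when it is bounded, has finite type support, and has stalks finitely generated over $R_0$. So (5.3) identifies $Sh_!(\mathrm{Bun}_G(X,S))$ with those modules over the structure sheaf of $\mathrm{Loc}(X,S)$ whose underlying complex on $\mathfrak L$ is coherent. These form $\mathrm{Coh}(\mathrm{Loc}(X,S))$, which proves Corollary 1.1.2. ∎

## References

[AB] S. Arkhipov, R. Bezrukavnikov, *Perverse sheaves on affine flags and Langlands dual group*, Israel J. Math. 170 (2009).

[AG] D. Arinkin, D. Gaitsgory, *Singular support of coherent sheaves and the geometric Langlands conjecture*, Selecta Math. 21 (2015).

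[AGKRRV] D. Arinkin, D. Gaitsgory, D. Kazhdan, S. Raskin, N. Rozenblyum, Y. Varshavsky, *The stack of local systems with restricted variation and geometric Langlands theory with nilpotent singular support*, arXiv:2010.01906.

[B] R. Bezrukavnikov, *On two geometric realizations of an affine Hecke algebra*, Publ. Math. IHÉS 123 (2016).

[Be1] D. Beraldo, *The topological chiral homology of the spherical category*, J. Topol. 12 (2019).

[Be2] D. Beraldo, *On the geometric Ramanujan conjecture*, arXiv:2103.17211.

[BF] R. Bezrukavnikov, M. Finkelberg, *Equivariant Satake category and Kostant–Whittaker reduction*, Mosc. Math. J. 8 (2008).

[BGMRR] R. Bezrukavnikov, D. Gaitsgory, I. Mirković, S. Riche, L. Rider, *An Iwahori–Whittaker model for the Satake category*, J. Éc. polytech. Math. 6 (2019).

[BN1] D. Ben-Zvi, D. Nadler, *Betti Geometric Langlands*, arXiv:1606.08523.

[BN2] D. Ben-Zvi, D. Nadler, *Betti spectral gluing*, Adv. Math. 380 (2021).

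[DG] V. Drinfeld, D. Gaitsgory, *Compact generation of the category of D-modules on the stack of G-bundles on a curve*, Camb. J. Math. 3 (2015).

[DT1] G. Dhillon, J. Taylor, *The universal monodromic Arkhipov–Bezrukavnikov equivalence*, arXiv:2501.14156.

[DT2] G. Dhillon, J. Taylor, *Tame local Betti geometric Langlands*, arXiv:2501.14157.

[F] J. Færgeman, *Motivic realization of rigid G-local systems on curves and tamely ramified geometric Langlands*, arXiv:2405.18268.

[FK] J. Færgeman, M. Kjærsgaard, *Local constancy of the Betti automorphic category over the moduli of curves*, arXiv:2610.12384.

[FR] J. Færgeman, S. Raskin, *Non-vanishing of geometric Whittaker coefficients for reductive groups*, arXiv:2207.02955.

[G] D. Gaitsgory, *Construction of central elements in the affine Hecke algebra via nearby cycles*, Invent. Math. 144 (2001).

[GLC] D. Gaitsgory, S. Raskin, et al., *Proof of the geometric Langlands conjecture I–V*, arXiv:2405.03599, 2405.03648, 2409.07051, 2409.08670, 2409.09856.

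[KS] M. Kashiwara, P. Schapira, *Sheaves on Manifolds*, Springer, 1990.

[Na] T. Nam, *Iwahori Fundamental Local Equivalence*, arXiv:2608.04207.

[NY1] D. Nadler, Z. Yun, *Geometric Langlands correspondence for SL(2), PGL(2) over the pair of pants*, arXiv:1610.08398.

[NY2] D. Nadler, Z. Yun, *Spectral action in Betti Geometric Langlands*, arXiv:1611.04078.

[NY3] D. Nadler, Z. Yun, *Automorphic gluing functor in Betti Geometric Langlands*, arXiv:2105.12318.

[Sch] J. Schürmann, *Topology of Singular Spaces and Constructible Sheaves*, Birkhäuser, 2003.

[T] J. Taylor, *The tilting property of Whittaker averaged central sheaves*, arXiv:2606.25387.

[U] N. uit de Bos, *An explicit geometric Langlands correspondence for the projective line minus four points*, arXiv:1906.03240.
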